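\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[numbers]{natbib}
\usepackage[colorlinks]{hyperref}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\area}{\mathsf{area}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\conv}{\mathsf{conv}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\OAR}{\textbf{Out-and-Round}}

\title{Sharp Thresholds for Sampling Lattice Points in Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm to sample and approximately count the integer points of a convex body $K\subset\R^n$ given by a membership oracle. It runs in polynomial time if the surface area of $K$ is at most $2-1/\poly(n)$ times its volume, and the constant $2$ is a sharp threshold. If $K$ contains a ball of radius $r\ge3\sqrt n$, its complexity is $\exp(O(n^2/r^2))$ times a polynomial, and this exponent is optimal up to a constant factor. Hence the inner radius needed for polynomial time is $\Theta(n/\sqrt{\log n})$; the previous bound for general convex bodies was $\tilde O(n^{3/2})$. We also prove that $|K\cap\Z^n|\le\int e^{-3\,\dist(y,K)^2}\dd y$. This is the inequality conjectured by Wills with $3$ in place of $\pi$, and $3$ is the best possible constant.
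\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Many counting problems ask for the number $G(K)=|K\cap\Z^n|$ of integer points in a convex body $K\subset\R^n$, or for a uniformly random one. The continuous versions are well understood: since the work of Dyer, Frieze and Kannan~\cite{DFK91}, we can sample from $K$ and estimate its volume in polynomial time from a membership oracle. The discrete versions contain integer programming, so they need an assumption. Barvinok~\cite{Bar94} counts exactly in polytopes of fixed dimension. In high dimension, the standard approach is to draw a continuous sample and round it, which works when $K$ is large compared with the lattice. Dyer, Kannan and Mount~\cite{DKM97} and Morris~\cite{Mor02} did this for contingency tables. The general result is due to Kannan and Vempala~\cite{KV97}: if a polytope with $m$ facets contains a ball of radius $\Omega(n\sqrt{\log m})$, then its volume approximates $G(K)$ within a constant factor, and its lattice points can be sampled in polynomial time. See also~\cite{BH10} for estimates in structured polytopes, and~\cite{Ge23} for a recent practical method.

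The dependence on $m$ leaves a gap. It comes from a union bound over the facets, and it gives nothing new for polytopes with $2^{\Omega(n)}$ facets, for spectrahedra, or for bodies given by an oracle. For these, the best condition we know of is an inner radius $\Omega(n^{3/2})$, under which one can round to the nearest lattice point. (Both conditions can be relaxed by a factor $\log n$ if we allow polynomially many trials.) The examples in~\cite{KV97} only show that a radius of roughly $n$ is necessary.

In this paper we close this gap, with matching upper and lower bounds. We also find a sharp threshold that does not depend on the dimension. We describe the two conditions in turn.

\paragraph{Inner radius.}
A ball of radius $\sqrt n/2$ always contains a lattice point, so finding one point in a body with a larger inner radius is trivial. Sampling is harder, because most of the lattice points may lie in a part of $K$ with very little volume. Our first question is:
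\begin{center}
{\em How large a ball must a convex body contain for its lattice points\\ to be sampled and counted in polynomial time?}
\end{center}
We show that the answer is $\Theta(n/\sqrt{\log n})$. Below this radius the complexity grows as $\exp(\Theta(n^2/r^2))$, and it reaches $2^{\Theta(n)}$ when $r$ is of order $\sqrt n$.

\paragraph{Volume growth.}
Our approach comes from the work of Vempala and Wibisono~\cite{VW26} on sampling nonconvex bodies. They study the \textbf{In-and-Out} algorithm of Kook, Vempala and Zhang~\cite{KVZ24}, which steps out of the body and then tries to step back in. They bound the chance of returning from a point $y$ by a function of the distance from $y$ to the body, and integrate this bound against the volume of the enlarged bodies. The cost of returning then depends only on the \emph{volume growth} of the body. For convex $K$, volume growth is controlled by the \emph{outer isoperimetry}
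$$\xi(K)=\frac{\area(\partial K)}{\Vol(K)}.$$

We apply this idea to the set $K\cap\Z^n$, which is not even connected, with randomized rounding as the step back in. The facets then play no role, and the natural parameter is $\xi(K)$. An inner radius $r$ implies $\xi(K)\le n/r$, but a bound on $\xi(K)$ is a much weaker assumption: a wide slab of thickness $1.01$ has $\xi(K)<2$. Bokowski, Hadwiger and Wills~\cite{BHW72} proved that every convex body with $\xi(K)<2$ contains a lattice point. This suggests a second question:
\begin{center}
{\em Does the condition $\xi(K)<2$, which guarantees that a lattice point exists,\\ also suffice to sample and count the lattice points?}
\end{center}
We show that it does, at a cost proportional to $1/(2-\xi(K))$, and that both problems are intractable just above $2$.

\subsection{Algorithm: Out-and-Round}

Let $\Pi(y)$ be the point of $K$ nearest to $y$. Define the weight $w$ and the tent function $\Lambda$ by
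$$w(y)=\Big(1-\frac{\dist(y,K)^2}{2n}\Big)_+^{2n},\qquad \Lambda(t)=(1-|t|)_+ .$$
For a vector $x$ we write $\Lambda(x)=\prod_i\Lambda(x_i)$. The algorithm repeats independent copies of the following \emph{trial} until one of them returns a point.

\begin{algorithm}[H]
\caption{One trial of \OAR{}.}
\begin{algorithmic}[1]
\STATE \textbf{Out:} Sample $y\in\R^n$ with density proportional to $w$. Let $g=y-\Pi(y)$.
\STATE \textbf{Round:} Independently for each $i$, choose $z_i\in\Z$ with probability
$$\Lambda(z_i-y_i)\,\exp\big(-4g_i(z_i-y_i)-2g_i^2\big).$$
With the remaining probability, \textbf{fail}.
\STATE \textbf{Accept:} If $z\in K$, return $z$ with probability
$$A(y,z)=\frac{\exp\big(4\langle g,z-y\rangle+2\|g\|^2\big)}{2\,w(y)}.$$
Otherwise, \textbf{fail}.
\end{algorithmic}
\end{algorithm}

The weight $w$ behaves like $e^{-\dist(y,K)^2}$. We use this particular form because it is the marginal of the uniform distribution on a convex body in $\R^{5n}$. When $g=0$, Step~2 is the unbiased randomized rounding of~\cite{RT87}, which is also the rounding used in~\cite{KV97}. When $y\notin K$, we tilt the rounding toward $K$, and Step~3 undoes the tilt. Tilting by a supporting hyperplane and correcting by rejection is a known way to implement the Gaussian step of proximal samplers~\cite{LST21,DL25}. Here it makes the output \emph{exactly} uniform, even at lattice points near which $K$ has almost no volume.

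\subsection{Main results: Complexity of sampling and counting lattice points}

As usual, the input is a membership oracle for $K$ together with $x_0,r,R$ such that $B(x_0,r)\subseteq K\subseteq B(x_0,R)$. Let $\size(K)=n+\log(2+R+1/r)$. Time counts oracle queries and operations on real numbers. Theorem~\ref{Thm:Upper} is proved in Appendix~\ref{App:UpperProof}.

\begin{theorem}\label{Thm:Upper}
Let $K\subset\R^n$ be a convex body, $n\ge2$, and let $\varepsilon\in(0,\frac12)$. Assume one of the following:
\begin{enumerate}
\item $\xi(K)<2$, and set $\Gamma=66/(2-\xi(K))$; or
\item $r\ge3\sqrt n$, and set $\Gamma=\exp(9\max\{1,n^2/r^2\})$.
\end{enumerate}
Then \OAR{} can be implemented so that it returns each point of $K\cap\Z^n$ with probability between $\frac{1-\varepsilon}{G(K)}$ and $\frac{1+\varepsilon}{G(K)}$. The expected number of trials is at most $\Gamma$, and each trial takes time $\poly(\size(K),\log\frac1\varepsilon)$. Moreover, $G(K)$ can be estimated within a factor $1\pm\varepsilon$, with probability at least $\frac34$, in expected time $\Gamma\cdot\poly(\size(K),\frac1\varepsilon)$.
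\end{theorem}

The algorithm does not need to know $\xi(K)$ or $\Gamma$. Its guarantee is pointwise, so it holds in R\'enyi divergence of every order. For polytopes with polynomially many facets, the method of~\cite{KV97} with polynomially many trials already reaches the radius in part~2. For these polytopes, the gains are part~1 and the polylogarithmic dependence on $1/\varepsilon$.

Both parts are tight, even for easier tasks and a stronger oracle. By \emph{coarse sampling} we mean sampling within total variation distance $\frac14$ of the uniform distribution on $K\cap\Z^n$, when this set is nonempty. By \emph{coarse counting} we mean estimating $G(K)$ within a factor $2$ with probability at least $\frac34$. Theorem~\ref{Thm:Lower} is proved in Appendix~\ref{App:Lower}.

\begin{theorem}\label{Thm:Lower}
There is an absolute constant $c>0$ such that every randomized algorithm for coarse sampling or coarse counting needs, in the worst case, the following number of queries to a separation oracle.
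\begin{enumerate}
\item For any $\gamma\in(0,1]$, at least $\frac14e^{(n-1)/8}$ on bodies with $\xi(K)\le2+\gamma$, $r=\frac14$ and $R=O(n/\gamma)$.
\item For any $r$ with $\sqrt n\le r\le n/200$, at least $\frac14\exp(c\,n^2/r^2)$ on bodies that contain a given ball of radius $r$ and have $R=\poly(n)$.
\end{enumerate}
Furthermore, it is NP-hard to decide whether a rational polytope, given by inequalities and satisfying $\xi(K)\le2+2^{-n}$, contains a lattice point.
\end{theorem}

Our analysis also gives the sharp form of a classical inequality. Let $V_0,\dots,V_n$ be the intrinsic volumes. Wills~\cite{Wil73} conjectured in 1973 that $G(K)\le\sum_jV_j(K)$, and Hadwiger~\cite{Had75} observed that this sum equals $\int e^{-\pi\,\dist(y,K)^2}\dd y$. The conjecture is false: Hadwiger~\cite{Had79} disproved it for $n\ge441$, and Betke and Henk~\cite{BH93} for $n\ge207$. It becomes true when $\pi$ is replaced by $3$. Theorem~\ref{Thm:Wills} is proved in Appendix~\ref{App:WillsProof}.

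\begin{theorem}\label{Thm:Wills}
For every $n$ and every convex body $K\subset\R^n$,
$$G(K)\ \le\ \int_{\R^n}e^{-3\,\dist(y,K)^2}\dd y\ =\ \sum_{j=0}^n\Big(\frac\pi3\Big)^{(n-j)/2}V_j(K).$$
For every $c>3$, there are $n$ and $K\subset\R^n$ with $G(K)>\int e^{-c\,\dist(y,K)^2}\dd y$.
\end{theorem}

We are not aware of an earlier bound with leading term $\Vol(K)$ whose coefficients do not grow with $n$ for fixed $n-j$. See~\cite{GW93,HW08} for the history, and~\cite{WX26} for recent bounds of a different kind, in terms of successive minima. Together with Lemmas~\ref{Lem:BHW} and~\ref{Lem:Weight} below, Theorem~\ref{Thm:Wills} gives, with $\xi=\xi(K)$,
$$1-\frac\xi2\ <\ \frac{G(K)}{\Vol(K)}\ \le\ 1+\sqrt{\frac\pi3}\;\xi\,e^{\xi^2/12}.$$
So an inner radius $n$ makes the volume a constant-factor approximation of $G(K)$ for every convex body. This removes the factor $\sqrt{\log m}$ from the theorem of~\cite{KV97}.

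\section{Preliminaries}

\paragraph{Notation and definitions.}
A convex body is a compact convex set with nonempty interior. We write $\|\cdot\|$ for the Euclidean norm, $B_t$ for the ball of radius $t$ around $0$, and $\omega_k$ for the volume of the unit ball in $\R^k$. The enlarged body is $K_t=K\oplus B_t$, where $\oplus$ is the Minkowski sum. At a point $q$, a \emph{separation oracle} either reports that $q\in K$ or returns a halfspace that contains $K$ but not $q$.

We use three standard estimates. If $X$ has mean zero and takes values in an interval of length $1$, then $\E e^{\theta X}\le e^{\theta^2/8}$ (Hoeffding's lemma). If $s$ is uniform in $\{-1,1\}^k$, then $\E e^{\langle v,s\rangle}\le e^{\|v\|^2/2}$, so $\Pr(\langle\nu,s\rangle>t)\le e^{-t^2/2}$ for unit vectors $\nu$ and $t\ge0$. Finally, comparing Taylor coefficients gives
\begin{equation}\label{Eq:Sinh}
\int_{-1/2}^{1/2}e^{\theta u}\dd u=\frac{\sinh(\theta/2)}{\theta/2}\le e^{\theta^2/24}.
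\end{equation}

\subsection{Volume growth of convex bodies}

The following consequence of the Brunn--Minkowski theorem is in~\cite[Lemma~1 and the comment after it]{VW26}.

\begin{lemma}\label{Lem:Growth}
For a convex body $K$ and $t\ge0$, we have $\Vol(K_t)\le(1+t\,\xi(K)/n)^n\,\Vol(K)\le e^{t\,\xi(K)}\Vol(K)$. If $K$ contains a ball of radius $r$, then $\xi(K)\le n/r$.
\end{lemma}

The intrinsic volumes are defined by Steiner's formula $\Vol(K_t)=\sum_{k=0}^n\omega_k\,t^k\,V_{n-k}(K)$. We also use that surface area is monotone under inclusion of convex bodies. See~\cite{Sch14} for both facts.

\subsection{Lattice points and surface area}

\begin{lemma}[Bokowski, Hadwiger and Wills~\cite{BHW72}]\label{Lem:BHW}
Every convex body satisfies $G(K)>\Vol(K)-\frac12\area(\partial K)$.
\end{lemma}

\subsection{Review: Algorithms for continuous convex bodies}

\begin{lemma}\label{Lem:Tools}
Given a membership oracle for a convex body $K$, the data $x_0,r,R$, and $\delta\in(0,\frac12)$, we can compute each of the following.
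\begin{enumerate}
\item For a given $y$, a point within distance $\delta$ of $\Pi(y)$, deterministically, in time polynomial in $\size(K)$, $\log(2+\|y-x_0\|)$ and $\log\frac1\delta$~\cite[Theorem~4.3.13]{GLS93}.
\item A random point within total variation distance $\delta$ of the uniform distribution on $K$, in time $\poly(\size(K),\log\frac1\delta)$~\cite{LV06a,LV06b}.
\item An estimate of $\Vol(K)$ within a factor $1\pm\delta$, with probability at least $\frac{15}{16}$, in time $\poly(\size(K),\frac1\delta)$~\cite{DFK91,LV06b}.
\end{enumerate}
\end{lemma}

The theorem cited in part~1 approximately minimizes a convex function over $K$, here $x\mapsto\|x-y\|^2$. An approximate minimizer is close to $\Pi(y)$ because $\|x-\Pi(y)\|^2\le\|x-y\|^2-\dist(y,K)^2$ for all $x\in K$.

\section{Analysis of the Out-and-Round algorithm}

This section states the steps toward Theorem~\ref{Thm:Upper}, whose proofs are in Appendix~\ref{App:Analysis}. Lemma~\ref{Lem:Trial} shows that a trial succeeds with probability $G(K)/(2Z)$, where
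$$Z=\int_{\R^n}w(y)\dd y.$$
Lemma~\ref{Lem:Weight} bounds $Z$ from above using volume growth. Lemma~\ref{Lem:SumInt} compares lattice sums with integrals, and Lemma~\ref{Lem:Many} uses it to bound $G(K)$ from below. Lemma~\ref{Lem:Implement} implements a trial with a membership oracle.

\subsection{Output distribution of one trial}

\begin{lemma}\label{Lem:Trial}
We have $w(y)\le e^{-\dist(y,K)^2}$ for all $y$. The probabilities in Step~2 sum to at most $1$, for any vector $g$. Whenever Step~2 produces $z\in K$, we have $A(y,z)\le\frac12$. One trial returns each $z\in K\cap\Z^n$ with probability exactly $1/(2Z)$.
\end{lemma}

\paragraph{Comparison with the continuous case:}
In~\cite{KVZ24,VW26}, the \emph{local conductance} at $y$ is the probability that a Gaussian step from $y$ lands in the body, and its integral is the volume. The analogue here is the probability that unbiased rounding of $y$ lands in $K$:
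$$\ell(y)=\sum_{z\in K\cap\Z^n}\Lambda(z-y),\qquad \int_{\R^n}\ell(y)\dd y=G(K).$$
The two kinds of containment contrasted in~\cite{VW26} both appear.
\begin{itemize}
\item An empty \emph{ball} around $y$ shows only that $\ell(y)=0$ when $\dist(y,K)\ge\sqrt n$. We must then enlarge $K$ by about $\sqrt n$, which leads to the radius $n^{3/2}$.
\item An empty \emph{halfspace}, taken at the nearest point $\Pi(y)$, gives $\ell(y)\le e^{-2\dist(y,K)^2}$ by Hoeffding's lemma. This is the discrete form of the Gaussian bound in~\cite{KVZ24}. It uses one halfspace for each $y$, so there is no union bound over facets.
\end{itemize}

\subsection{Bound on the total weight under volume growth}

The next lemma is the counterpart of the escape probability bound in~\cite[Lemma~6]{VW26}, and we prove it by the same integration over distances.

\begin{lemma}\label{Lem:Weight}
Let $K$ be a convex body with $\xi(K)\le\xi$. For all $c>0$ and $\lambda>\xi$,
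\begin{align*}
\int e^{-c\,\dist(y,K)^2}\dd y&\le\Big(1+\sqrt{\pi/c}\;\xi\,e^{\xi^2/(4c)}\Big)\Vol(K),\\
\int e^{-\lambda\,\dist(y,K)}\dd y&\le\frac{\lambda}{\lambda-\xi}\,\Vol(K).
\end{align*}
\end{lemma}

\subsection{Comparison of lattice sums and integrals}

For a convex function $\varphi\colon\R^n\to\R$, let
$$Q\varphi(y)=\min_{x\in\R^n}\big\{\varphi(x)+3\|x-y\|^2\big\}.$$

\begin{lemma}\label{Lem:SumInt}
Every convex $\varphi\colon\R^n\to\R$ satisfies
\begin{equation}\label{Eq:Tau}
\sum_{z\in\Z^n}e^{-\varphi(z)}\le\int_{\R^n}e^{-Q\varphi(y)}\dd y.
\end{equation}
If $\varphi$ is also $L$-Lipschitz in the Euclidean norm, then
\begin{equation}\label{Eq:Lip}
e^{-L^2/24}\int e^{-\varphi}\ \le\ \sum_{z\in\Z^n}e^{-\varphi(z)}\ \le\ e^{L^2/12}\int e^{-\varphi}.
\end{equation}
\end{lemma}

Hoeffding's lemma gives~\eqref{Eq:Tau} with $2$ in place of $3$. To reach $3$, we compute both sides exactly in dimension one. We then pass to higher dimensions one coordinate at a time, as Maurey~\cite{Mau91} does for his convex infimum convolution inequality.

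\subsection{Bound on the number of lattice points}

When $\xi(K)\ge2$, Lemma~\ref{Lem:BHW} gives no information, and we use the inner radius instead.

\begin{lemma}\label{Lem:Many}
Suppose the convex body $K$ contains a ball of radius $r\ge3\sqrt n$, and let $b=\max\{1,n/r\}$. Then $G(K)\ge\frac12e^{-5b^2}\Vol(K)$.
\end{lemma}

\subsection{Implementation with a membership oracle}

\begin{lemma}\label{Lem:Implement}
Let $\varepsilon\in(0,\frac12)$. There is an implementation of one trial, running in time $\poly(\size(K),\log\frac1\varepsilon)$, that returns each $z\in K\cap\Z^n$ with probability between $\frac{1-\varepsilon/10}{2Z}$ and $\frac{1+\varepsilon/10}{2Z}$, and returns no other point. Also, $Z$ can be estimated within a factor $1\pm\varepsilon/10$, with probability at least $\frac78$, in time $\poly(\size(K),\frac1\varepsilon)$.
\end{lemma}

This lemma makes no assumption on $\xi(K)$ or on the size of $r$. So for every convex body with a lattice point, we can sample in expected time $Z/G(K)$ times a polynomial.

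\section{Discussion and future work}

We have located the boundary of efficient lattice point sampling in two parameters: it is at $2$ for the outer isoperimetry, and at $\Theta(n/\sqrt{\log n})$ for the inner radius. One algorithm attains both, and its cost is governed by the volume growth of the body.

We have not optimized the polynomial factors, and the constants in the exponents of Theorems~\ref{Thm:Upper} and~\ref{Thm:Lower} are far apart. Our results also do not cover bodies for which $2-\xi(K)$ is positive but superpolynomially small. A natural next step is to treat logconcave functions restricted to $\Z^n$, for which Lemma~\ref{Lem:SumInt} already applies. Finally, we used convexity to obtain the empty halfspace and to bound $G(K)$ from below. It is open which regularity conditions on the nonconvex bodies of~\cite{VW26} allow their lattice points to be sampled at the same scale.

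\appendix

\section{Proofs for the analysis of Out-and-Round}\label{App:Analysis}

\subsection{Proof of Lemma~\ref{Lem:Trial}}

\begin{proof}
Write $d=\dist(y,K)=\|g\|$. We have $1-x\le e^{-x}$ for all $x$, and $1-x\ge e^{-2x}$ for $x\in[0,\frac12]$. Hence
\begin{equation}\label{Eq:w}
w(y)\le e^{-d^2}\ \text{ always},\qquad w(y)\ge e^{-2d^2}\ \text{ if } d\le\sqrt n.
\end{equation}
The numbers $\Lambda(k-y_i)$, $k\in\Z$, form a probability distribution with mean $y_i$, supported on $\{\lfloor y_i\rfloor,\lfloor y_i\rfloor+1\}$. Hoeffding's lemma with $\theta=-4g_i$ gives $\sum_k\Lambda(k-y_i)e^{-4g_i(k-y_i)}\le e^{2g_i^2}$. So Step~2 is well defined, and it produces $z$ with probability
\begin{equation}\label{Eq:Round}
\Lambda(z-y)\exp\big(-4\langle g,z-y\rangle-2\|g\|^2\big).
\end{equation}

Suppose $z\in K$ and $\Lambda(z-y)>0$. Then $d\le\|z-y\|<\sqrt n$. By convexity $\langle g,z-\Pi(y)\rangle\le0$, so $\langle g,z-y\rangle\le-d^2$. The numerator of $A(y,z)$ is therefore at most $e^{-2d^2}$, which is at most $w(y)$ by~\eqref{Eq:w}. Thus $A(y,z)\le\frac12$.

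Multiplying~\eqref{Eq:Round} by $A(y,z)$, the probability of returning $z$ given $y$ is $\Lambda(z-y)/(2w(y))$. We have just seen that $w>0$ wherever $\Lambda(z-y)>0$. So the trial returns $z$ with probability
$$\int\frac{w(y)}{Z}\cdot\frac{\Lambda(z-y)}{2w(y)}\dd y=\frac1{2Z}\int\Lambda(z-y)\dd y=\frac1{2Z}.\qedhere$$
\end{proof}

\subsection{Proof of Lemma~\ref{Lem:Weight}}

\begin{proof}
Write $e^{-cd^2}=\int_d^\infty2ct\,e^{-ct^2}\dd t$ and exchange the order of integration:
\begin{equation}\label{Eq:Layer}
\int e^{-c\,\dist(y,K)^2}\dd y=\int_0^\infty2ct\,e^{-ct^2}\,\Vol(K_t)\dd t.
\end{equation}
By Lemma~\ref{Lem:Growth} and integration by parts, this is at most $\Vol(K)$ times
$$\int_0^\infty2ct\,e^{-ct^2}e^{\xi t}\dd t=1+\xi\int_0^\infty e^{\xi t-ct^2}\dd t\le1+\xi\sqrt{\pi/c}\;e^{\xi^2/(4c)}.$$
In the same way, $\int e^{-\lambda\,\dist(y,K)}\dd y=\int_0^\infty\lambda e^{-\lambda t}\Vol(K_t)\dd t\le\frac{\lambda}{\lambda-\xi}\Vol(K)$.
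\end{proof}

\subsection{Proof of Lemma~\ref{Lem:SumInt}}

\begin{proof}
Let $Q_i$ be the operation $Q$ applied to the $i$-th coordinate only. It maps finite convex functions to finite convex functions, since it is a partial minimization of a jointly convex function that is coercive in the minimized variable. Put $\varphi_0=\varphi$ and $\varphi_i=Q_i\varphi_{i-1}$, so that $\varphi_n=Q\varphi$. Define
$$S_i=\int_{\R^i}\ \sum_{z\in\Z^{n-i}}e^{-\varphi_i(y,z)}\dd y .$$
Fix all coordinates except the $i$-th, and apply Lemma~\ref{Lem:OneDim} below to $\varphi_{i-1}$ in that coordinate. Summing and integrating over the other coordinates gives $S_{i-1}\le S_i$. Hence $S_0\le S_n$, which is~\eqref{Eq:Tau}.

Now let $\varphi$ be $L$-Lipschitz. Then $Q\varphi(y)\ge\varphi(y)+\min_{t\ge0}(3t^2-Lt)=\varphi(y)-L^2/12$, which gives the upper bound in~\eqref{Eq:Lip}. For the lower bound, let $v$ be a subgradient of $\varphi$ at $z\in\Z^n$, so $\|v\|\le L$. By~\eqref{Eq:Sinh},
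$$\int_{[-\frac12,\frac12]^n}e^{-\varphi(z+u)}\dd u\le e^{-\varphi(z)}\int_{[-\frac12,\frac12]^n}e^{-\langle v,u\rangle}\dd u\le e^{-\varphi(z)}e^{L^2/24}.$$
Summing over $z$ finishes the proof.
\end{proof}

\subsubsection{Helper lemma in dimension one}

\begin{lemma}\label{Lem:OneDim}
Every convex $\varphi\colon\R\to\R$ satisfies $\sum_{k\in\Z}e^{-\varphi(k)}\le\int_\R e^{-Q\varphi}$.
\end{lemma}

\begin{proof}
If $\varphi$ is bounded above on a half-line, then the right side is infinite, since $Q\varphi\le\varphi$. So we may assume that $\varphi$ grows at least linearly in both directions. All series below then converge absolutely. Replacing $\varphi$ by its linear interpolation between consecutive integers increases $\varphi$ and keeps the left side fixed. So we may also assume that $\varphi$ is linear on each interval $[k,k+1]$, with nondecreasing slopes $a_k$.

Let $f_k=e^{-\varphi(k)}$ and $I_k=\int_k^{k+1}e^{-\varphi}$. Direct integration gives
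\begin{equation}\label{Eq:Piece}
f_k-f_{k+1}=a_kI_k,\qquad \frac{f_k+f_{k+1}}2=\frac{a_k}2\coth\Big(\frac{a_k}2\Big)I_k,
\end{equation}
where $\frac a2\coth\frac a2$ is read as $1$ at $a=0$.

If $s$ is a subgradient of $\varphi$ at $x$, then $x$ attains the minimum that defines $Q\varphi(x+s/6)$. Therefore $Q\varphi(x+s/6)=\varphi(x)+s^2/12$. We use this in two ways:
\begin{itemize}
\item with $x\in[k,k+1]$ and $s=a_k$, which covers the interval $[k+\frac{a_k}6,\,k+1+\frac{a_k}6]$;
\item with $x=k$ and $s\in[a_{k-1},a_k]$, which covers the interval $[k+\frac{a_{k-1}}6,\,k+\frac{a_k}6]$.
\end{itemize}
These intervals tile $\R$. Let $\Phi(a)=\frac16\int_0^ae^{-s^2/12}\dd s$, which is bounded. Summation by parts and~\eqref{Eq:Piece} give
\begin{align*}
\int e^{-Q\varphi}&=\sum_ke^{-a_k^2/12}I_k+\sum_kf_k\big(\Phi(a_k)-\Phi(a_{k-1})\big)\\
&=\sum_k\big(e^{-a_k^2/12}+a_k\Phi(a_k)\big)I_k .
\end{align*}
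By~\eqref{Eq:Piece} we also have $\sum_kf_k=\sum_k\frac{a_k}2\coth(\frac{a_k}2)I_k$. It remains to show that
$$e^{-a^2/12}+a\,\Phi(a)\ge\frac a2\coth\frac a2\qquad\text{for all }a\in\R.$$
Both sides are even and equal to $1$ at $a=0$. For $a>0$, let
$$D(a)=\frac{e^{-a^2/12}}a+\Phi(a)-\frac12\coth\frac a2 .$$
Then $D(a)\to0$ as $a\downarrow0$, and
$$D'(a)=\frac1{4\sinh^2(a/2)}-\frac{e^{-a^2/12}}{a^2}.$$
This is nonnegative by the square of~\eqref{Eq:Sinh}. Hence $D\ge0$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lem:Many}}

\begin{proof}
Let $B(x_0,r)\subseteq K$ and $t=3b/2$. Since $r\ge3\sqrt n$, we have $t\le r/2$. Define the shrunken body
$$K'=x_0+(1-t/r)(K-x_0),\qquad V'=\Vol(K').$$
By convexity, $K'\oplus B_t\subseteq K$. Since $K'$ contains a ball of radius $r/2$, Lemma~\ref{Lem:Growth} gives $\xi(K')\le2b$. Since $1-x\ge4^{-x}$ on $[0,\frac12]$,
$$V'\ge4^{-nt/r}\Vol(K)\ge e^{-2.1b^2}\Vol(K).$$

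Let $S(\lambda)=\sum_{z\in\Z^n}e^{-\lambda\,\dist(z,K')}$. The function $\lambda\,\dist(\cdot,K')$ is convex and $\lambda$-Lipschitz. So~\eqref{Eq:Lip} and Lemma~\ref{Lem:Weight} give
$$S(8b)\ge e^{-8b^2/3}\,V',\qquad S(4b)\le e^{4b^2/3}\cdot2V'.$$
A lattice point in $K$ contributes at most $1$ to $S(8b)$. A lattice point outside $K$ has $\dist(z,K')>t$, so it contributes at most $e^{-4bt}=e^{-6b^2}$ times its contribution to $S(4b)$. Therefore
$$G(K)\ge S(8b)-e^{-6b^2}S(4b)\ge e^{-8b^2/3}\big(1-2e^{-2b^2}\big)V'\ge\tfrac12e^{-8b^2/3}V'.$$
The claim follows because $\frac83+2.1<5$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lem:Implement}}

For $t>0$, define the convex body
$$\hat K(t)=\big\{(y,u)\in\R^n\times\R^{4n}\colon\dist(y,K)^2+\|u\|^2\le t^2\big\}=(K\times\{0\})\oplus B_t ,$$
and let $\hat K=\hat K(\sqrt{2n})$. The fiber of $\hat K$ over $y$ has volume $\omega_{4n}(2n)^{2n}w(y)$. So if $(y,u)$ is uniform in $\hat K$, then $y$ has density $w/Z$, and $Z=\Vol(\hat K)/(\omega_{4n}(2n)^{2n})$.

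\begin{proof}[Proof of Lemma~\ref{Lem:Implement}]
The estimate of $Z$ follows from Lemma~\ref{Lem:Lifted} below. For the trial, note that $Z\le\bar Z:=(2R+2\sqrt{2n})^n$. Set $\delta=\varepsilon/(100\sqrt n\,\bar Z)$, so that $\log\frac1\delta$ is polynomial in $\size(K)$ and $\log\frac1\varepsilon$.

We use Lemma~\ref{Lem:Lifted} to draw $y$ within total variation distance $\delta$ of $w/Z$, and we fail if $\|y-x_0\|>R+\sqrt{2n}$. We use Lemma~\ref{Lem:Tools} to compute $\tilde g$ with $\|\tilde g-g\|\le\delta$. We then run Steps~2 and~3 with $\tilde g$ in place of $g$, and with $\tilde w=(1-\|\tilde g\|^2/(2n))_+^{2n}$ in place of $w(y)$. Step~2 is well defined by Lemma~\ref{Lem:Trial}.

Suppose $z\in K$ and $\Lambda(z-y)>0$, so that $\|g\|\le\|z-y\|<\sqrt n$. Replacing $g$ by $\tilde g$ changes $4\langle g,z-y\rangle+2\|g\|^2$ by at most $10\delta\sqrt n$. The function $s\mapsto2n\log(1-s^2/(2n))$ is $6\sqrt n$-Lipschitz on $[0,1.1\sqrt n]$, so $|\log\tilde w-\log w(y)|\le6\delta\sqrt n$. The acceptance probability is thus at most $\frac12e^{16\delta\sqrt n}\le1$, and Step~3 is well defined.

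The two exponential factors still cancel. So given $y$, the trial returns $z$ with probability $\Lambda(z-y)/(2\tilde w)$, which is within a factor $e^{\pm6\delta\sqrt n}$ of its ideal value. Averaging over $y$, the probability of returning $z$ lies between
$$\frac{e^{-6\delta\sqrt n}}{2Z}-\delta\qquad\text{and}\qquad\frac{e^{6\delta\sqrt n}}{2Z}+\delta .$$
We have $6\delta\sqrt n\le0.06\,\varepsilon$ and $2\delta Z\le0.02\,\varepsilon$, so the relative error is at most $\varepsilon/10$.
\end{proof}

\subsubsection{Helper lemma on the lifted body}

We can only test membership in $\hat K$ approximately. Choosing the radius at random hides the errors.

\begin{lemma}\label{Lem:Lifted}
Let $\delta\in(0,\frac12)$. Using the membership oracle for $K$, we can sample within total variation distance $\delta$ of the uniform distribution on $\hat K$ in time $\poly(\size(K),\log\frac1\delta)$. We can also estimate $\Vol(\hat K)$ within a factor $1\pm\delta$, with probability at least $\frac78$, in time $\poly(\size(K),\frac1\delta)$.
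\end{lemma}

\begin{proof}
Let $t_0=\sqrt{2n}$ and $\eta=\delta/(20n)$, and choose $t$ uniformly in $[t_0,t_0+\eta]$. The body $\hat K(t)$ contains $\hat K$, and it lies in the dilate of $\hat K$ about $(x_0,0)$ by the factor $t/t_0\le1+\eta$. Hence
$$1\le\Vol(\hat K(t))/\Vol(\hat K)\le e^{5n\eta}=e^{\delta/4},$$
and the two uniform distributions are within total variation distance $\delta/4$.

Run the sampling or volume algorithm of Lemma~\ref{Lem:Tools} on $\hat K(t)$ with accuracy $\delta/4$. As input we give it the center $(x_0,0)$ and the radii $t_0$ and $R+t_0+1$, which are valid for every $t$. Let $T$ be the bound on its number of queries, and stop it if it exceeds its bounds. A query $q=(y,u)$ asks whether $D(q):=(\dist(y,K)^2+\|u\|^2)^{1/2}$ is at most $t$. We answer no if $q$ is outside the outer ball. Otherwise we compute $D(q)$ within $\rho=\delta\eta\,2^{-T-4}$ by part~1 of Lemma~\ref{Lem:Tools}, and compare the result with $t$. This takes polynomial time, since $\log\frac1\rho=O(T+\log\frac n\delta)$.

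Fix the internal randomness of the algorithm. It is then a binary decision tree of depth at most $T$ that does not depend on $t$, so it has fewer than $2^T$ possible queries. All our answers are correct unless $t$ is within $\rho$ of $D(q)$ for one of these queries. This has probability at most $2^T\cdot2\rho/\eta=\delta/8$.

For sampling, the total error is at most $\frac\delta4+\frac\delta4+\frac\delta8\le\delta$. For the volume, the failure probability is at most $\frac1{16}+\frac\delta8\le\frac18$, and $(1+\frac\delta4)e^{\delta/4}\le1+\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Upper}}\label{App:UpperProof}

\begin{proof}
We run independent trials as implemented in Lemma~\ref{Lem:Implement}. Each succeeds with the same probability $p$, which is within a factor $1\pm\varepsilon/10$ of $G(K)/(2Z)$.

\paragraph{(1) Expected number of trials:}
This is $1/p\le3Z/G(K)$. By Lemma~\ref{Lem:Trial} and Lemma~\ref{Lem:Weight} with $c=1$, for any $\xi\ge\xi(K)$,
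$$Z\le\big(1+\sqrt\pi\,\xi\,e^{\xi^2/4}\big)\Vol(K).$$
In case~1 we take $\xi=2$ and get $Z\le11\Vol(K)$. Lemma~\ref{Lem:BHW} gives $G(K)>\frac12(2-\xi(K))\Vol(K)$. So $1/p\le66/(2-\xi(K))$.

In case~2 we take $\xi=b=\max\{1,n/r\}$. Since $b\le e^{b^2/4}$, we get $Z\le3e^{b^2/2}\Vol(K)$. With Lemma~\ref{Lem:Many}, this gives $1/p\le18e^{5.5b^2}\le e^{9b^2}$.

\paragraph{(2) Error guarantee:}
The first successful trial returns each lattice point of $K$ with probability $1/G(K)$ times a factor between $\frac{1-\varepsilon/10}{1+\varepsilon/10}$ and $\frac{1+\varepsilon/10}{1-\varepsilon/10}$. This factor lies in $[1-\varepsilon,1+\varepsilon]$.

\paragraph{(3) Counting:}
Run trials until $k=\lceil800/\varepsilon^2\rceil$ of them have succeeded, and let $N$ be the number of trials. Then $N$ has mean $k/p\le k\Gamma$ and variance at most $k/p^2$. By Chebyshev's inequality, $|Np/k-1|\le\varepsilon/10$ with probability at least $\frac78$. Let $\hat Z$ be the estimate from Lemma~\ref{Lem:Implement}, and output $2\hat Zk/N$. With probability at least $\frac34$, its ratio to $G(K)$ lies between $\frac{(1-\varepsilon/10)^2}{1+\varepsilon/10}$ and $\frac{(1+\varepsilon/10)^2}{1-\varepsilon/10}$, and so in $[1-\varepsilon,1+\varepsilon]$.
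\end{proof}

\section{Details for the Wills inequality}

\subsection{Proof of Theorem~\ref{Thm:Wills}}\label{App:WillsProof}

\begin{proof}
\textbf{The inequality.} Let $\varphi=\lambda\,\dist(\cdot,K)^2$ with $\lambda>0$. For all $x$ and $y$, the triangle and Cauchy--Schwarz inequalities give
$$\dist(y,K)^2\le\big(\dist(x,K)+\|x-y\|\big)^2\le\Big(\frac1\lambda+\frac13\Big)\big(\varphi(x)+3\|x-y\|^2\big).$$
So $Q\varphi\ge\frac{3\lambda}{3+\lambda}\dist(\cdot,K)^2$. By~\eqref{Eq:Tau},
$$G(K)\le\sum_ze^{-\varphi(z)}\le\int\exp\Big(-\frac{3\lambda}{3+\lambda}\dist(y,K)^2\Big)\dd y .$$
Let $\lambda\to\infty$ and use dominated convergence. The expression in intrinsic volumes follows from~\eqref{Eq:Layer} and Steiner's formula, because $\omega_k\int_0^\infty2ct\,e^{-ct^2}t^k\dd t=(\pi/c)^{k/2}$.

\medskip\noindent
\textbf{Optimality.} Like Betke and Henk~\cite{BH93}, we use cross-polytopes. Fix $\theta>0$, and let $K=\{x\colon\|x\|_1\le\rho\}$ with $\rho=\lceil n^{3/2}/\theta\rceil$. Take $n$ large, so that $\rho\ge n$. The inner radius is $\rho/\sqrt n$, so $\xi(K)\le\theta$. Also $\Vol(K)=(2\rho)^n/n!$.

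By Lemma~\ref{Lem:Cross} below with $v=-\frac12\one$, we have $G(K)=2^n\,\E\binom{\rho-S+n}{n}$, where $S$ is binomial with parameters $n$ and $\frac12$. Hence
$$\frac{G(K)}{\Vol(K)}=\E\prod_{j=1}^n\Big(1+\frac{j-S}\rho\Big).$$
Let $X=\frac{n+1}2-S$. Since $|j-S|/\rho=O(n^{-1/2})$, the logarithm of the product is
$$\sum_j\frac{j-S}\rho-\sum_j\frac{(j-S)^2}{2\rho^2}+O(n^{-1/2})=\frac{nX}\rho-\frac{n(n^2-1)/12+nX^2}{2\rho^2}+O(n^{-1/2}).$$
By the central limit theorem, this converges in distribution to a Gaussian with mean $-\theta^2/24$ and variance $\theta^2/4$. Fatou's lemma gives
$$\liminf_{n\to\infty}\frac{G(K)}{\Vol(K)}\ge e^{\theta^2/8-\theta^2/24}=e^{\theta^2/12}.$$
On the other hand, Lemma~\ref{Lem:Weight} bounds $\int e^{-c\,\dist(y,K)^2}\dd y$ by $(1+\sqrt{\pi/c}\,\theta\,e^{\theta^2/(4c)})\Vol(K)$. If $c>3$, this factor is smaller than $e^{\theta^2/12}$ for large $\theta$. Fix such a $\theta$ and take $n$ large.
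\end{proof}

\begin{remark}
Since $\omega_k^{1/k}$ decreases in $k$, Theorem~\ref{Thm:Wills} and Steiner's formula give $G(K)\le\Vol(K_t)$ for $t=\sqrt{\pi/3}\;\omega_n^{-1/n}$, in every dimension. Small balls around a lattice point show that $t\ge\omega_n^{-1/n}$ is necessary, so this radius is optimal up to a factor $1.024$. Bokowski~\cite{Bok75} proved that $t=\omega_n^{-1/n}$ suffices for $n\le5$.
\end{remark}

\subsubsection{Helper lemma on shifted cross-polytopes}

\begin{lemma}\label{Lem:Cross}
Let $F(t)=\binom{\lfloor t\rfloor+m}{m}$ for $t\ge0$, and $F(t)=0$ for $t<0$. For $v\in[-\frac12,\frac12]^m$ and $\rho>0$,
$$\big|\{x\in\Z^m\colon\|x-\tfrac12\one-v\|_1\le\rho\}\big|=2^m\,\E\,F\big(\rho-\tfrac m2+\langle\sigma,v\rangle\big),$$
where $\sigma$ is uniform in $\{-1,1\}^m$.
\end{lemma}

\begin{proof}
Each integer can be written uniquely as $x_i=\frac12+\sigma_i(a_i+\frac12)$, with $\sigma_i=\pm1$ and an integer $a_i\ge0$. Then $|x_i-\frac12-v_i|=a_i+\frac12-\sigma_iv_i$. For fixed $\sigma$, the constraint reads $\sum_ia_i\le\rho-\frac m2+\langle\sigma,v\rangle$. Finally, $F(t)$ is the number of nonnegative integer vectors in $\R^m$ with sum at most $t$.
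\end{proof}

\section{Proofs of the lower bounds}\label{App:Lower}

Both oracle bounds hide a part of the body in the direction of a random vertex of a cube. This device is familiar from lower bounds for volume and diameter~\cite{Ele86,LS92}. What we need in addition is that the hidden part contains most of the lattice points.

\subsection{Helper lemma on hidden parts}

\begin{lemma}\label{Lem:Hide}
Let $K^0\subseteq K^s$ be convex bodies, where $s$ is random. Suppose that for each $q\notin K^0$ there is a halfspace $H_q\supseteq K^0$ with $q\notin H_q$ and $\Pr_s(K^s\not\subseteq H_q)\le p$. Then there are separation oracles for these bodies with the following property. For any randomized algorithm that makes at most $T$ queries, and any event, the probabilities of the event for its output on $K^0$ and on $K^s$ differ by at most $Tp$.
\end{lemma}

\begin{proof}
At $q\notin K^0$, the oracle for $K^0$ returns $H_q$. The oracle for $K^s$ returns $H_q$ if $K^s\subseteq H_q$, and any valid answer otherwise. Run the algorithm on both bodies with the same input and the same randomness. The queries in the run on $K^0$ are independent of $s$. So each of them has a different answer for $K^s$ with probability at most $p$. If none does, the two runs are identical.
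\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Lower}: outer isoperimetry}

\begin{proof}
Let $m=n-1$, $\eta=\gamma/16$, $L=4m/\gamma$, and $o=\frac12\one\in\R^m$. For $s$ uniform in $\{-1,1\}^m$, define
\begin{align*}
K^0&=\conv\Big(\big(\{0\}\times B(o,\sqrt m/4)\big)\cup\big([\eta,1-\eta]\times B(o,L)\big)\Big),\\
K^s&=\conv\big(K^0\cup\{(0,o+s/2)\}\big).
\end{align*}
Each of these bodies contains $[\eta,1-\eta]\times B(o,L)$ and is contained in $[0,1]\times B(o,L)$. So we may take center $(\frac12,o)$, $r=\frac14$ and $R=L+1$. By monotonicity of surface area,
\begin{equation}\label{Eq:Xi}
\xi\le\frac{2+m/L}{1-2\eta}=\frac{2+\gamma/4}{1-\gamma/8}\le2+\gamma .
\end{equation}
A lattice point in any of the bodies has first coordinate $0$. Every point of $\Z^m$ is at distance at least $\sqrt m/2$ from $o$. Hence $K^0$ has no lattice point, and the only lattice point of $K^s$ is $(0,o+s/2)$.

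For $q\notin K^0$, let $H_q$ be any halfspace that contains $K^0$ but not $q$, and let $(\nu_0,\nu)$ be its outer normal. Since $H_q$ contains $\{0\}\times B(o,\sqrt m/4)$, it contains $K^s$ unless $\langle\nu,s\rangle>\|\nu\|\sqrt m/2$. So Lemma~\ref{Lem:Hide} applies with $p=e^{-m/8}$.

A coarse counting algorithm outputs $0$ with probability at least $\frac34$ on $K^0$, and at most $\frac14$ on $K^s$. So $Tp\ge\frac12$. A coarse sampler outputs $(0,o+s/2)$ with probability at least $\frac34$ on $K^s$. When run on $K^0$ and stopped after $T$ queries, it does so with probability at most $2^{-m}\le\frac12$. By the coupling in the proof of Lemma~\ref{Lem:Hide}, $Tp\ge\frac14$. This proves part~1.

For NP-hardness, let $Ay\le b$ be an integer system in $m$ variables that includes the constraints $0\le y_i\le1$. Define $\eta$ and $L$ as above with $\gamma=2^{-n}$. Let $D=L\max_i\|A_i\|_1+\|b\|_\infty$, where the $A_i$ are the rows of $A$, and let
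$$K=\big\{(t,y)\colon0\le t\le1-\eta,\ \|y\|_\infty\le L,\ Ay\le b+(tD/\eta)\one\big\}.$$
This description has polynomial size. The polytope lies between the boxes $[\eta,1-\eta]\times[-L,L]^m$ and $[0,1]\times[-L,L]^m$, so~\eqref{Eq:Xi} holds again. Its lattice points are the points $(0,y)$, where $y$ is a $0/1$ solution of $Ay\le b$. Deciding whether such a solution exists is NP-hard.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Lower}: inner radius}

By Lemma~\ref{Lem:Cross}, a cross-polytope has many more lattice points when it is centered at an integer point than when it is centered at $\frac12\one$. We let $k$ extra variables control the center, and we hide the values of these variables that make it nearly integral.

\begin{proof}
Set
$$k=\Big\lfloor\frac{n^2}{8000\,r^2}\Big\rfloor,\qquad m=n-k,\qquad M=10\lceil r\rceil,\qquad U=\lceil r\sqrt n\rceil,\qquad a=\frac mU .$$
Since $\sqrt n\le r\le n/200$, we have $5\le k\le n/2\le m$ and $a\le1$. Since $U\le2r\sqrt n$,
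\begin{equation}\label{Eq:Gap}
a^2m=\frac{m^3}{U^2}\ge\frac{n^2}{32\,r^2}\ge250\,k .
\end{equation}

\paragraph{(1) The bodies:}
Fix a map $j\colon\{1,\dots,m\}\to\{1,\dots,k\}$ that takes each value at most $2m/k$ times. For $y\in[-M,M]^k$, define $v(y)\in[-\frac12,\frac12]^m$ by $v(y)_i=y_{j(i)}/(2M)$. Let
$$P=\big\{(y,x)\in[-M,M]^k\times\R^m\colon\|x-\tfrac12\one-v(y)\|_1\le U+\tfrac m2\big\}.$$
For $s$ uniform in $\{-1,1\}^k$, let
\begin{align*}
Y^0&=\{y\in[-M,M]^k\colon\|y\|\le M\sqrt k/10\},\\
C^s&=\{y\colon0.9M\le s_iy_i\le M\text{ for all }i\}.
\end{align*}
Define $K^0=P\cap(Y^0\times\R^m)$ and $K^s=P\cap(\conv(Y^0\cup C^s)\times\R^m)$.

All these bodies lie in $P$, which has diameter $\poly(n)$. They all contain the ball of radius $r$ around $(0,\frac12\one)$. Indeed, if $\|y\|\le r$ and $\|x-\frac12\one\|\le r$, then $y\in Y^0$ and
$$\|x-\tfrac12\one-v(y)\|_1\le r\sqrt m+\frac{mr}{2M}\le U+\frac m2 .$$

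\paragraph{(2) Lattice points in a fiber:}
Let $N(y)$ be the number of $x\in\Z^m$ with $(y,x)\in P$. Write $v=v(y)$ and $X=\langle\sigma,v\rangle$, so that $|X|\le m/2$. By Lemma~\ref{Lem:Cross}, $N(y)=2^m\,\E F(U+X)$. We claim that, with $N_0=2^mF(U)$,
\begin{equation}\label{Eq:Fiber}
\tfrac14\,e^{a^2\|v\|^2/10}\ \le\ N(y)/N_0\ \le\ 2\,e^{a^2\|v\|^2/2}.
\end{equation}
For an integer $t\ge U$, we have $F(t+1)/F(t)=1+m/(t+1)\le e^a$. As $F$ is nondecreasing, $F(U+X)\le F(U)(1+e^{aX})$. Taking expectations gives the upper bound.

If also $t+1\le U+m/2$, then $F(t+1)/F(t)\ge1+2a/3\ge e^{a/2}$, because $a\le1$. So $F(U+X)\ge F(U)\,e^{-1/2}e^{aX/2}$ when $X\ge0$. Since $X$ is symmetric,
$$\E\big[e^{aX/2}\,\one_{X\ge0}\big]\ge\tfrac12\,\E e^{aX/2}=\tfrac12\prod_i\cosh(av_i/2)\ge\tfrac12\,e^{a^2\|v\|^2/10}.$$
The last step uses $\cosh u\ge e^{2u^2/5}$ for $|u|\le1$. Since $\frac12e^{-1/2}\ge\frac14$, this proves~\eqref{Eq:Fiber}.

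\paragraph{(3) Most lattice points are hidden:}
For $y\in Y^0$ we have $\|v(y)\|^2\le\frac{2m}k\cdot\frac{\|y\|^2}{4M^2}\le\frac m{200}$. For $y\in C^s$ we have $\|v(y)\|^2\ge0.45^2m\ge\frac m5$. The set $Y^0$ has at most $(2M+1)^k$ lattice points, and $C^s$ has $(M/10+1)^k$. By~\eqref{Eq:Fiber} and~\eqref{Eq:Gap},
$$\frac{G(K^s)}{G(K^0)}\ge\frac{20^{-k}}8\exp\Big(\frac{a^2m}{50}-\frac{a^2m}{400}\Big)\ge\frac18e^{(4.375-3)k}\ge100 .$$

\paragraph{(4) The queries:}
Let $q=(y,x)\notin K^0$. If $q\notin P$, let $H_q$ be a halfspace that contains $P$ but not $q$. Otherwise $\|y\|>M\sqrt k/10$. In this case let $\nu=y/\|y\|$ and
$$H_q=\{(y',x')\colon\langle\nu,y'\rangle\le M\sqrt k/10\}.$$
The maximum of $\langle\nu,\cdot\rangle$ over $C^s$ is $0.95M\langle\nu,s\rangle+\frac M{20}\|\nu\|_1$, and $\|\nu\|_1\le\sqrt k$. So $K^s\subseteq H_q$ unless $\langle\nu,s\rangle>\sqrt k/20$. Thus Lemma~\ref{Lem:Hide} applies with $p=e^{-k/800}$.

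A coarse sampler outputs a point of $K^0$ with probability at least $\frac34$ on $K^0$, and at most $\frac14+\frac1{100}$ on $K^s$. A coarse counting algorithm outputs a number at most $2G(K^0)$ with probability at least $\frac34$ on $K^0$, and at most $\frac14$ on $K^s$. In both cases $Tp\ge\frac13$. Therefore
$$T\ge\tfrac13e^{k/800}\ge\tfrac14\exp(c\,n^2/r^2),\qquad c=\frac1{800\cdot8000}.\qedhere$$
\end{proof}

\end{document}
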